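\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\di}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diver}{div}
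\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{\textbf{Regularity, rigidity and point charges in nonlinear electrostatics with a maximal field strength}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation
\[
-\diver\big(\mu(|Du|)Du\big)=\rho,\qquad |Du|\le 1\qquad\text{in }\Omega\subset\R^m,
\]
where the permittivity $\mu(t)=g'(t)/t$ of the Lagrangian $g$ is an arbitrary smooth, positive, nondecreasing function that blows up at $t=1$. For $\mu=(1-t^2)^{-1/2}$ this is the Born--Infeld equation, whose theory rests on its interpretation as the mean curvature equation in Minkowski space. We show that the two basic theorems of that theory do not depend on this interpretation. Entire solutions with $\rho=0$ are affine for every such $\mu$ and in every dimension, which extends the Calabi--Cheng--Yau theorem. The Bartnik--Simon theorem on bounded charges holds under a mild further condition, satisfied whenever $g'$ is convex. Neither result requires an upper bound on the growth of $\mu$ or on the ellipticity ratio. We then classify the models in which every finite measure, or equivalently every dipole, generates a field. They are those for which $\int_0^1g'(t)(1-t)^{(m-3)/2}\di t=\infty$. In three dimensions, this means that the Lagrangian is unbounded.
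\end{abstract}

\tableofcontents

\section{Introduction}

Born and Infeld \cite{BI} introduced a maximal field strength into electromagnetism in order to give point charges a finite energy. Many later models share this feature. If the maximal strength is normalized to $1$, the electrostatics of such a model is described by the action
\[
I_\rho(v)\doteq\int_\Omega g(|Dv|)\di x-\langle\rho,v\rangle,\qquad |Dv|\le1,
\]
where $\rho$ is the charge and $g(t)=\mathcal L(t^2/2)$, with $\mathcal L\in C^\infty([0,\frac12))$ and $\mathcal L(0)=0$. We call $\mu(t)\doteq g'(t)/t$ the \emph{permittivity}, and we say that $g$ is \emph{admissible} if
\begin{equation}\label{G1}\tag{$\mathcal G_1$}
\mu(0)=1,\qquad \mu'\ge0,\qquad \lim_{t\to1}\mu(t)=\infty .
\end{equation}
The first condition is a normalization and the second expresses causality (see the Appendix). Without the third, the flux is bounded and a large constant charge density generates no field. The potential is required to solve
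\begin{equation}\label{E}\tag{$\mathcal E$}
\left\{\begin{aligned}
-\diver\big(\mu(|Du|)Du\big)&=\rho &&\text{in }\Omega\subset\R^m,\\
u&=\phi &&\text{on }\partial\Omega .
\end{aligned}\right.
\end{equation}
When $\Omega=\R^m$ and $m\ge3$, the boundary condition becomes $u\to0$ at infinity. The family $\mu=(1-t^2)^{-\gamma}$, $\gamma>0$, contains the Born--Infeld model ($\gamma=\frac12$), the logarithmic model ($\gamma=1$, see \cite{So}) and the rational model ($\gamma=2$, see \cite{LZ}).

In the Born--Infeld case, \eqref{E} prescribes the mean curvature of the graph of $u$ in Minkowski space. We keep the geometric vocabulary for every $g$. A locally Lipschitz function $u$ on an open set $O$ is
\begin{itemize}
\item[-] \emph{weakly spacelike} if $|Du|\le1$ a.e.;
\item[-] \emph{spacelike} if, in addition, it has no \emph{light segment}, that is, no segment $\overline{xy}\subset O$ with $|u(x)-u(y)|=|x-y|>0$;
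\item[-] \emph{strictly spacelike} if $u\in C^1(O)$ and $|Du|<1$.
\end{itemize}

The theory of the Born--Infeld equation is built on the rigidity theorem of Calabi \cite{Ca} and Cheng--Yau \cite{CY} and on the regularity theorem of Bartnik--Simon \cite{BS}. The proofs use the geometry of the graph, through Simons' identity, the Jacobi equation and the Laplacian of the Lorentzian distance. These tools are not available for other Lagrangians. One would like to know which parts of the theory follow from the maximal field strength alone, and which models provide a field for every distribution of point charges. We answer as follows.
\begin{itemize}
\item[$(i)$] The Calabi--Cheng--Yau theorem holds for every admissible $g$, in every dimension (Theorem \ref{T:bern}).
\item[$(ii)$] The Bartnik--Simon theorem holds for every admissible $g$ if $\rho=0$. It holds for all bounded $\rho$ if, for instance, $g'$ is convex (Theorem \ref{T:reg}).
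\item[$(iii)$] Problem \eqref{E} is solvable for all finite measures if and only if
\begin{equation}\label{J}
\cJ_m(g)\doteq\int_0^1g'(t)(1-t)^{\frac{m-3}2}\di t=\infty .
\end{equation}
Otherwise, it already fails for two opposite point charges (Theorems \ref{T:meas} and \ref{T:measRm}).
\end{itemize}

\medskip
\noindent\textbf{Notation and agreements.}\\
Throughout, $m\ge2$ and $g$ is admissible. We set $g(1)\doteq g(1^-)\in(0,\infty]$, $g'(1)\doteq\infty$, and
\[
\sigma(p)\doteq\mu(|p|)p,\qquad \cQ u\doteq\diver\sigma(Du),\qquad \kappa(t)\doteq\frac{tg''(t)}{g'(t)}=1+\frac{t\mu'(t)}{\mu(t)}\ge1 .
\]
We call $\sigma(Du)$ the \emph{flux}; its length is $g'(|Du|)$. The function $\kappa$ is the ellipticity ratio of $\cQ$. The space of finite signed Borel measures on $\Omega$ is denoted by $\cM(\Omega)$.

\subsection{Known results for bounded domains}

Let $\Omega$ be a bounded domain, with no regularity assumption. For $\phi\in C(\partial\Omega)$, let $\cY_\phi(\Omega)$ be the set of weakly spacelike functions in $C(\overline\Omega)$ that equal $\phi$ on $\partial\Omega$. We write $\phi\in\cS(\partial\Omega)$ if $\cY_\phi(\Omega)$ contains a spacelike function.

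\begin{definition}
A weakly spacelike function $u$ \emph{weakly solves} $-\cQ u=\rho$ in an open set $O$ if $g'(|Du|)\in L^1_\loc(O)$ and
\[
\int_O\sigma(Du)\cdot D\eta\di x=\langle\rho,\eta\rangle\qquad\forall\,\eta\in\Lip_c(O).
\]
It is a \emph{weak solution} to \eqref{E} if, moreover, $O=\Omega$ and $u\in\cY_\phi(\Omega)$, or $u\to0$ at infinity when $\Omega=\R^m$.
\end{definition}

For the Born--Infeld model, Bartnik and Simon \cite{BS} obtained a strictly spacelike solution for all $\phi\in\cS(\partial\Omega)$ and $\rho\in L^\infty(\Omega)$. Klyachin and Miklyukov \cite{KM} treated point charges, with a smallness condition if $m\ge3$. Byeon, Ikoma, Malchiodi and Mari \cite{BIMM} took up the problem for general measures. In the plane, they solved it when $\rho$ is locally in $L^2$ outside a compact set of zero length. For $m\ge3$, they found measures for which the minimizer of $I_\rho$ is not a solution, and they identified light segments as the obstruction. De Filippis and Mingione \cite{DM} recently excluded light segments for $\rho\in L^{m-1}_\loc$, and determined the sharp threshold in the Lorentz scale.

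Much less is known for other Lagrangians. To our knowledge, general operators with a singular permittivity have mostly been studied under radial symmetry, as in \cite{BJM,MP,LZ}. Operators given by series of $p$-Laplacians are considered in \cite{ACPR}.

\subsection{Our contributions for bounded domains}

For the regularity theory with nonzero charge, we use the condition
\begin{equation}\label{G2}\tag{$\mathcal G_2$}
\int_0^1\min\Big\{\kappa(t),\frac1{1-t}\Big\}\di t=\infty .
\end{equation}
Both functions in the minimum have divergent integral, so \eqref{G2} only rules out very irregular behavior of $g''$. It holds whenever $g'$ is convex near $1$ (Lemma \ref{L:convex}), and it places no bound on the growth of $\mu$.

\begin{theorem}\label{T:reg}
Let $g$ be admissible. Assume that $\rho=0$ or that \eqref{G2} holds.
\begin{itemize}
\item[\rm(i)] If $\Omega$ is a bounded domain, $\phi\in\cS(\partial\Omega)$ and $\rho\in L^\infty(\Omega)$, then \eqref{E} has a unique weak solution. It is strictly spacelike, belongs to $W^{2,2}_\loc(\Omega)$, and is smooth on every open set where $\rho$ is smooth.
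\item[\rm(ii)] Let $u$ weakly solve $-\cQ u=\rho\in L^\infty_\loc(O)$. Then every light segment of $u$ continues, in both directions, for as long as it stays in $O$. On every open set containing no light segment, $u$ has the regularity in {\rm(i)}.
\end{itemize}
\end{theorem}

For measures the answer depends on the model. The next theorem does not use \eqref{G2}.

\begin{theorem}\label{T:meas}
Let $g$ be admissible and $m\ge2$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $\cJ_m(g)=\infty$;
\item[\rm(ii)] \eqref{E} has a weak solution for every bounded domain $\Omega\subset\R^m$, every $\phi\in\cS(\partial\Omega)$ and every $\rho\in\cM(\Omega)$;
\item[\rm(iii)] \eqref{E} has a weak solution for $\Omega=B_1$, $\phi=0$ and every dipole $\rho=a(\delta_x-\delta_y)$ with $a>0$ and $x,y\in B_1$.
\end{itemize}
When these hold, the solution in {\rm(ii)} is unique and spacelike. It is smooth and strictly spacelike outside $\supp\rho$.
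\end{theorem}

The proofs have three ingredients.
\begin{itemize}
\item[$(\mathcal P1)$] Proposition \ref{P:grad} (\textbf{gradient estimate}): if the chords of one fixed length have slope at most $1-\eps$, then $|Du|\le1-\theta$. For $\rho=0$, the ratio $\theta/\eps$ depends only on $m$. We double the variables, following Ishii and Lions \cite{IL}, and choose the test function so that the large coefficient $\kappa$ only meets terms with a favorable sign.
\item[$(\mathcal P2)$] Proposition \ref{P:conc} (\textbf{non-concentration}): the flux cannot concentrate unless there are light segments. By Lemma \ref{L:seg}, a function with integrable flux has none when \eqref{J} holds.
\item[$(\mathcal P3)$] Theorem \ref{T:dip} (\textbf{saturation}): if $\cJ_m(g)<\infty$, only a bounded amount of flux can pass between two point charges at a given distance.
\end{itemize}

\subsection{Known results for $\Omega=\R^m$}

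Entire solutions of the Born--Infeld equation with $\rho=0$ are affine. This is due to Calabi \cite{Ca} for $m\le4$ and to Cheng and Yau \cite{CY} for all $m$. Solutions vanishing at infinity were obtained for radial or locally bounded charges in \cite{BDP}, for $L^q$ charges with $q>m$ in \cite{Ha,BoI}, and for $L^2_\loc$ charges in \cite{BIMM}, in each case under a condition on $\rho$ at infinity. Point charges are studied in \cite{Ki,BCF,BIMM}.

Liu and Zhang \cite{LZ} considered general Lagrangians with $g(1)=\infty$ and asked whether the minimizer of $I_\rho$ is a weak solution. They proved that it is when $\rho$ is radial.

\subsection{Our contributions for $\Omega=\R^m$}

\begin{theorem}\label{T:bern}
Let $g$ be admissible and $m\ge2$. If $u$ weakly solves $\cQ u=0$ in $\R^m$, then $u$ is affine.
\end{theorem}

No condition is imposed at infinity. The equation degenerates as $|Du|\to1$, and $\kappa$ may grow and oscillate arbitrarily fast. The main step is Proposition \ref{P:tilt}: if a solution is uniformly close to $e\cdot x$, with $|e|=1$, then its gradient can approach the unit sphere only near $e$. This is analogous to the one-sided estimate of Evans and Smart \cite{ES} for infinity harmonic functions, but it requires a different proof. We localize a two-point maximum principle by means of rotations and dilations, which preserve the equation, in place of a cut-off function.

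\begin{theorem}\label{T:measRm}
Let $g$ be admissible, $m\ge3$ and $\Omega=\R^m$.
\begin{itemize}
\item[\rm(i)] If $\cJ_m(g)=\infty$, then \eqref{E} has a unique weak solution for every $\rho\in\cM(\R^m)$. It is spacelike, it is smooth and strictly spacelike outside $\supp\rho$, and it has finite energy: $\int_{\R^m}g'(|Du|)|Du|\di x<\infty$.
\item[\rm(ii)] If $\cJ_m(g)<\infty$, there is $A=A(g,m)$ such that \eqref{E} has no weak solution for $\rho=a(\delta_x-\delta_y)$ when $x\ne y$ and $a>A|x-y|^{m-1}$.
\end{itemize}
\end{theorem}

Since $\cJ_3(g)=g(1)$, the criterion is particularly simple in physical space.

\begin{corollary}
In $\R^3$, an admissible model provides a finite-energy field for every finite configuration of point charges if and only if its Lagrangian is unbounded. In that case, it does so for every finite measure.
\end{corollary}

Weak solutions minimize $I_\rho$ (Remark \ref{R:min}), so this answers the question of \cite{LZ} for all finite measures in $\R^3$.

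\begin{remark}
For $\mu=(1-t^2)^{-\gamma}$, condition \eqref{J} reads $m\le2\gamma+1$. It holds for the logarithmic model when $m\le3$, for the rational model when $m\le5$, and for the Born--Infeld model only when $m=2$. In particular, Theorem \ref{T:measRm}(ii) shows that the solvability of the Born--Infeld equation for arbitrary point charges in $\R^3$, stated in \cite[Theorem 1.1]{Ki}, cannot hold for close charges of opposite sign. There is no conflict with \cite{KM,BCF,BIMM}, where, for $m\ge3$, the charges are small, well separated, or of the same sign.
\end{remark}

\subsection{Open problems and outline of the paper}

\begin{question}
Can \eqref{G2} be removed from Theorem \ref{T:reg}?
\end{question}

Condition \eqref{J} says that $y\mapsto g'(1-|y|^2)$ is not integrable near the origin of $\R^{m-1}$. For the Born--Infeld model this function behaves like $1/|y|$, which matches the exponent $m-1$ in \cite{BIMM,DM}.

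\begin{question}
Let $1<q<\infty$ and $\phi\in\cS(\partial\Omega)$. Is it true that charges in $L^q$ never produce light segments if and only if $g'(1-|y|^2)\notin L^q$ near the origin?
\end{question}

Section \ref{S:prel} collects standard facts, and Section \ref{S:basic} deals with light segments. Section \ref{S:tools} contains the three main estimates. They are applied in Section \ref{S:proofs}, where the existence, regularity and rigidity statements are proved. The nonexistence statements are proved in Section \ref{S:dip}.

\section{Preliminaries}\label{S:prel}

The Jacobian of $\sigma$ is $\mu(|p|)\,\mathsf a(p)$, where $\mathsf a(0)=I$ and
\begin{equation}\label{a}
\mathsf a(p)=I+\big(\kappa(|p|)-1\big)\frac{p\otimes p}{|p|^2}.
\end{equation}
Thus $\cQ u=\mu(|Du|)\tr(\mathsf a(Du)D^2u)$ for smooth, strictly spacelike $u$. We have $\mathsf a(p)\ge I$, and $\mathsf a(p)$ is the identity on $p^\perp$. Since $\mu\ge1$,
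\begin{equation}\label{mon}
(\sigma(p)-\sigma(q))\cdot(p-q)\ge|p-q|^2\qquad\text{for }|p|,|q|<1 .
\end{equation}
The equation $\cQ u=0$ is preserved by isometries of $\R^m$, by adding constants, by $u\mapsto-u$, and by the dilations $u\mapsto\ell u(\cdot/\ell)$.

\begin{lemma}[Comparison]\label{L:comp}
Let $u,v$ be weakly spacelike in $O$, with locally integrable fluxes, and let $\cQ u\ge\cQ v$ in the weak sense. If $\{u>v+s\}\Subset O$ for every $s>0$, then $u\le v$. In particular, \eqref{E} has at most one weak solution.
\end{lemma}

\begin{proof}
The function $\eta=(u-v-s)_+$ belongs to $\Lip_c(O)$. By \eqref{mon}, $\int|D\eta|^2\le\int(\sigma(Du)-\sigma(Dv))\cdot D\eta\le0$. Hence $\eta=0$.
\end{proof}

We set $T_s(t)\doteq\operatorname{sgn}(t)(|t|-s)_+$. If $u$ and $v$ have the same boundary values, then $T_s(u-v)$ has compact support for each $s>0$.

\begin{remark}\label{R:min}
A weak solution $u$ to \eqref{E} minimizes $I_\rho$ among weakly spacelike functions $v$ with the same boundary values. Indeed, by convexity,
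\[
\int_{\{|v-u|>s\}}g(|Dv|)\di x\ge\int_{\{|v-u|>s\}}g(|Du|)\di x+\langle\rho,T_s(v-u)\rangle,
\]
and we let $s\to0$.
\end{remark}

We shall use two known facts.
\begin{itemize}
\item[(F1)] If $\Omega$ is bounded, $\phi_j\to\phi$ uniformly and $u_j\in\cY_{\phi_j}(\Omega)$, then a subsequence converges in $C(\overline\Omega)$ to an element of $\cY_\phi(\Omega)$; see \cite[Proposition 3.5]{BIMM}.
\item[(F2)] Suppose that $u$ weakly solves $-\cQ u=\rho\in L^\infty$ in a ball, where $|Du|\le1-\theta$ for some $\theta>0$. Then the equation is uniformly elliptic. Hence $u\in W^{2,2}_\loc\cap C^{1,\alpha}_\loc$ for some $\alpha>0$, with interior estimates for $Du$ depending only on $g$, $\theta$, $\|\rho\|_\infty$ and the ball. This follows from difference quotients and \cite[Theorem 8.24]{GT}. If $\rho$ is smooth, so is $u$.
\end{itemize}

\section{Basic properties of light segments}\label{S:basic}

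\subsection{A class closed under limits}

For $\Lambda\ge0$, let $\cV_\Lambda(O)$ be the set of weakly spacelike $u$ that satisfy $|\cQ u|\le\Lambda$ in the following viscosity sense. Let $\varphi$ be $C^2$ near $x\in O$, with $|D\varphi(x)|<1$. If $u-\varphi$ has a local maximum at $x$, then $\cQ\varphi(x)\ge-\Lambda$. If it has a local minimum, then $\cQ\varphi(x)\le\Lambda$.

By the usual stability argument for viscosity solutions \cite{CIL}, $\cV_\Lambda(O)$ is closed under locally uniform convergence. The same argument applies when the $j$-th term of the sequence refers to a Lagrangian that coincides with $g$ on $[0,1-1/j]$.

\begin{lemma}\label{L:visc}
Let $|\rho|\le\Lambda$. Weak solutions of $-\cQ u=\rho$ belong to $\cV_\Lambda$. So do minimizers of $I_\rho$ in $\cY_\phi(\Omega)$ with finite action.
\end{lemma}

\begin{proof}
By symmetry, it suffices to consider maxima. If the property fails, we may assume that $u-\varphi$ has a strict local maximum $0$ at $x$, and that $|D\varphi|<1$ and $\cQ\varphi<-\Lambda$ near $x$. For small $s>0$, let $\eta=(u-\varphi+s)_+$ near $x$ and $\eta=0$ elsewhere. Then
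\[
\int\big(\rho\eta-\sigma(D\varphi)\cdot D\eta\big)\di x=\int(\rho+\cQ\varphi)\eta\di x<0 .
\]
For a weak solution, the left-hand side is nonnegative by \eqref{mon}. For a minimizer, convexity shows that it is at least $I_\rho(u-\eta)-I_\rho(u)\ge0$. Both cases give a contradiction.
\end{proof}

\subsection{Anti-peeling}

The radial barrier argument of \cite[Theorem 3.2]{BS} works for every admissible $g$.

\begin{lemma}\label{L:peel}
If $u\in\cV_\Lambda(O)$, every light segment $\overline{xy}\subset O$ extends beyond both of its endpoints. Consequently:
\begin{itemize}
\item[\rm(a)] if $\phi\in\cS(\partial\Omega)$, every $u\in\cV_\Lambda(\Omega)\cap\cY_\phi(\Omega)$ is spacelike;
\item[\rm(b)] if $u\in\cV_\Lambda(\R^m)$ is not spacelike, then $u(x)=u(0)+e\cdot x$ with $|e|=1$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to treat the upper endpoint, so suppose that $|e|=1$ and $u(te)=t$ for small $t\le0$. Let $r>0$ be small and $P=-re/2$. If $u(z)=u(P)+r$ for some $z\in\partial B_r(P)$, then $u(z)-u(P-re)=2r$. This forces $z=P+re$, and the segment extends.

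Otherwise, $u\le u(P)+r-\eps$ on $\partial B_r(P)$ for some $\eps>0$. For large $b$, define
\[
\Psi(s)=\int_0^s(g')^{-1}\Big(bt^{1-m}-\frac{\Lambda+1}m\,t\Big)\di t,\qquad 0\le s\le r .
\]
Then $0<\Psi'<1$ on $(0,r]$ and $\Psi(r)>r-\eps$. The function $\varphi=u(P)+\Psi(|\cdot-P|)$ solves $\cQ\varphi=-\Lambda-1$ away from $P$. Moreover, $u-\varphi$ vanishes at $P$, is negative on $\partial B_r(P)$ and is positive at $0$. At its maximum point, we contradict $u\in\cV_\Lambda$.

In case (a), a light segment would therefore extend to one with both ends on $\partial\Omega$. This is impossible, since $\phi$ has a spacelike extension. In case (b), $u(x_0+te)=u(x_0)+t$ for some $x_0,e$ and all $t\in\R$. Letting $t\to\pm\infty$ in $|u(x)-u(x_0)-t|\le|x-x_0-te|$ gives $u(x)=u(x_0)+e\cdot(x-x_0)$.
\end{proof}

\subsection{The flux near a light segment}

In polar coordinates, $\cJ_m(g)=\infty$ is equivalent to
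\begin{equation}\label{Jy}
\int_{\{y\in\R^{m-1}:\,|y|<s\}}g'(1-|y|^2)\di y=\infty\qquad\text{for one, or every, }s\in(0,1].
\end{equation}
For the Born--Infeld model, the following observation is contained in \cite{DM}.

\begin{lemma}\label{L:seg}
Let $\cJ_m(g)=\infty$. If $u$ is weakly spacelike and $g'(|Du|)\in L^1_\loc(O)$, then $u$ is spacelike.
\end{lemma}

\begin{proof}
After a translation and a dilation, suppose that $u(te)=t$ for $|t|\le2$. For small $y\perp e$,
\[
u(e+y)-u(-e+y)\ge4-2\sqrt{1+|y|^2}\ge2-|y|^2 .
\]
Thus $\int_{-1}^1\big(1-\partial_eu(te+y)\big)\di t\le|y|^2$. For a.e. such $y$, it follows that $|Du(te+y)|\ge1-|y|^2$ for a set of $t\in(-1,1)$ of measure at least $1$. Integrating in $y$, we contradict \eqref{Jy}.
\end{proof}

\section{Main tools}\label{S:tools}

\subsection{The gradient estimate}

\begin{proposition}\label{P:grad}
Let $u\in\cV_\Lambda(B_{3R})$, and assume that $\Lambda=0$ or that \eqref{G2} holds. Suppose that, for some $\eps\in(0,\frac14]$,
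\[
|u(x)-u(y)|\le(1-\eps)|x-y|\qquad\text{whenever }x,y\in B_{3R},\ \ |x-y|=R/8 .
\]
Then $|Du|\le1-\theta$ a.e. in $B_R$, where $\theta=\theta(g,m,\eps,R\Lambda)>0$. If $\Lambda=0$, one can take $\theta=\eps\exp(-3m/8)$.
\end{proposition}

\begin{proof}
Scale so that $R=1$, and move the origin to an arbitrary point of $B_R$. Let $f$ solve
\begin{equation}\label{ode}
f''=3mf'+\frac{2\Lambda}{\kappa(1-f')}\quad\text{on }[0,\tfrac18],\qquad f'(\tfrac18)=\eps,\quad f(0)=0 .
\end{equation}
Our assumption gives $\int_0^\eps\big(3ms+2\Lambda/\kappa(1-s)\big)^{-1}\di s=\infty$. Hence $f'$, obtained by integrating backwards from $\frac18$, stays in $(0,\eps]$. Set $\theta=f'(0)$; for $\Lambda=0$ this is the stated value. Define
\[
\Phi(x,y)=|x-y|-f\Big(|x-y|-\frac{|x|^2}8\Big)\qquad\text{on }K=\Big\{\frac{|x|^2}8\le|x-y|\le\frac18\Big\}.
\]
We claim that $u(x)-u(y)\le\Phi(x,y)$ on the compact set $K$. Taking $x=0$ then gives $u(0)-u(y)\le(1-\theta)|y|$ for $|y|\le\frac18$, which proves the proposition.

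The claim holds where $|x-y|=|x|^2/8$, because $u$ is $1$-Lipschitz. It holds where $|x-y|=\frac18$, because $f(\frac18)\le\eps/8$. If it fails somewhere, then $u(x)-u(y)-\Phi$ has a maximum at a point $(x,y)$ where both inequalities defining $K$ are strict. Write $r=|x-y|>0$ and $\nu=(x-y)/r$, and let $\perp$ denote projection onto $\nu^\perp$. At this point,
\[
p\doteq D_x\Phi=(1-f')\nu+\tfrac14f'x,\qquad q\doteq-D_y\Phi=(1-f')\nu .
\]
Since $|x|\le1$, both $|p|$ and $|q|$ lie in $(0,1)$. The second derivative of $\Phi$ in the direction $(\xi,\eta)$ is
\[
B(\xi,\eta)=(1-f')\frac{|(\xi-\eta)^\perp|^2}r-f''\Big(\nu\cdot(\xi-\eta)-\frac{x\cdot\xi}4\Big)^2+\frac{f'}4|\xi|^2 .
\]
In particular,
\begin{equation}\label{B1}
B(\xi,\xi)\le\tfrac14f'|\xi|^2,\qquad B(\nu,0)\le\tfrac14f',\qquad B(0,\nu)=-f'' .
\end{equation}
From $|x|^2\le8r$ and $f'\le\frac14$ we get $|p^\perp|^2/r\le f'/8$ and $(\nu-x/4)\cdot p\ge7/16$. As $f''\ge6f'$,
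\begin{equation}\label{B2}
B(p,0)\le\tfrac38f'-\tfrac16f''<0 .
\end{equation}

By the theorem of sums \cite[Theorem 3.2]{CIL}, for each $\iota>0$ there are symmetric matrices $\mathsf X,\mathsf Y$ with the following properties. The pair $(p,\mathsf X)$ lies in the closed superjet of $u$ at $x$, the pair $(q,\mathsf Y)$ lies in the closed subjet of $u$ at $y$, and
\[
\mathsf X(\xi,\xi)-\mathsf Y(\eta,\eta)\le B(\xi,\eta)+\iota(|\xi|^2+|\eta|^2)\qquad\forall\,\xi,\eta .
\]
For small $\iota$, \eqref{B2} gives $\mathsf X(p,p)\le0$. Let $\tr_\perp$ be the trace over $\nu^\perp$. By \eqref{a}, $\mu\ge1$ and $u\in\cV_\Lambda$,
\begin{align*}
\tr_\perp\mathsf X+\mathsf X(\nu,\nu)&\ge\tr(\mathsf a(p)\mathsf X)\ge-\Lambda,\\
\tr_\perp\mathsf Y+\kappa(1-f')\,\mathsf Y(\nu,\nu)&=\tr(\mathsf a(q)\mathsf Y)\le\Lambda .
\end{align*}
We subtract, use \eqref{B1} and let $\iota\to0$. The result is $\kappa(1-f')\,f''\le2\Lambda+mf'/4$, which contradicts \eqref{ode}.
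\end{proof}

A spacelike function satisfies the chord condition, for some $\eps$, on each ball compactly contained in its domain. Uniformly close functions satisfy it with $\eps/2$. This gives the following corollary.

\begin{corollary}\label{C:grad}
Assume that $\Lambda=0$ or that \eqref{G2} holds. Let $u_j\in\cV_\Lambda(O)$ converge locally uniformly to a spacelike function. Then, for each compact $K\subset O$, there is $\theta>0$ such that $|Du_j|\le1-\theta$ a.e. on $K$ for all large $j$. If $\Lambda=0$, the admissible Lagrangian may depend on $j$.
\end{corollary}

\subsection{Solutions close to a null plane}

\begin{proposition}\label{P:tilt}
For each $\tau\in(0,1)$ there are $\alpha,\lambda>0$, depending only on $m$ and $\tau$, with the following property. Let $u$ be a smooth, strictly spacelike solution of $\cQ u=0$ in $B_2$, and suppose that $|u(x)-u(0)-e\cdot x|\le\lambda$ in $B_2$ for a unit vector $e$. Then
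\begin{equation}\label{tilt}
|Du(0)|^2\le1-2\alpha\big(1-\tau-e\cdot Du(0)\big).
\end{equation}
\end{proposition}

We shall bound $u(x)-u(y)$ by a function of $x-y$ that is no longer radial, so the sign in \eqref{B2} is lost. With an ordinary cut-off, the gradients at $x$ and $y$ would have different lengths, and we would have to compare two unrelated values of $\kappa$. We avoid this by comparing the graph of $u$ with an optimally rotated and dilated copy of itself.

\begin{proof}
Assume that $u(0)=0$. The positive constants $c,C$ depend only on $m$. We shall take $G\ge1$ large, depending on $m$, and $\alpha\le\tau/8$ equal to a small dimensional multiple of $\tau^2$. Set
\[
r_0=\frac{\alpha\tau}{2G},\qquad\lambda=\frac{\tau r_0}8 .
\]

\noindent\textbf{Step 1:} \textsl{the two-point function.}
Write points of $\R\times\R^m$ as $Z=(Z^0,Z')$, and let $X=(u(x),x)$ and $Y=(u(y),y)$. Let $\mathfrak g$ be the Lie algebra of the linear maps
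\[
Z\mapsto\beta Z+(0,\mathsf AZ'),\qquad\beta\in\R,\quad\mathsf A\text{ skew-symmetric},
\]
with a fixed Euclidean norm. For $\omega\in\mathfrak g$, the map $\exp\omega$ is a dilation composed with a rotation of $\R^m$. It therefore sends graphs of solutions to graphs of solutions. For constants $c_0,M$ fixed below, define
\begin{align*}
\cN(z,\omega)&=-(1-\alpha+\alpha\tau)|z|-\alpha\,e\cdot z+G|z|^2+M\frac{|\omega|^2}{|z|},\\
\cH(x,y,\omega)&=Z^0+\cN(Z',\omega),\qquad\text{where }Z=X-(\exp\omega)Y,\\
\cF(x,y)&=\min\big\{\cH(x,y,\omega):\ |\omega|\le c_0|x-y|\big\}.
\end{align*}
To control $\cF$ near the diagonal, put $r=|x-y|$, $\nu=(x-y)/r$, $\omega=r\vartheta$, and
\[
V=\frac{\exp(r\vartheta)-I}r\,Y,\qquad\zeta=\nu-V' .
\]
Then $\cH=u(x)-u(y)+r\,h(\vartheta;r,\nu,Y,Gr)$, where
\[
h(\vartheta;r,\nu,Y,s)=-V^0-(1-\alpha+\alpha\tau)|\zeta|-\alpha\,e\cdot\zeta+s|\zeta|^2+M\frac{|\vartheta|^2}{|\zeta|}.
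\]
This function does not involve $u$ or $G$, and $V$ is smooth up to $r=0$. We let the parameters range over the compact set $r,s,\alpha,\tau\in[0,1]$, $|\nu|=|e|=1$, $|Y|\le2$.

At $\vartheta=0$ we have $\zeta=\nu$, and the Hessian in $\vartheta$ of $|\vartheta|^2/|\zeta|$ is $2I$. Fix $c_0=c_0(m)$ so that, for $|\vartheta|\le c_0$, we have $|\zeta-\nu|\le\frac12$ and this Hessian is at least $I$. Then fix $M=M(m)$ so large that $D^2_\vartheta h\ge I$ on that ball and $h>h(0)$ on its boundary. The minimum $h^*(r,\nu,Y,s)$ of $h$ over the ball is attained at a unique, interior, nondegenerate point. By the implicit function theorem, $h^*$ is smooth, and
\begin{equation}\label{hstar}
\cF=u(x)-u(y)+r\,h^*(r,\nu,Y,Gr),\qquad\|h^*\|_{C^2}\le C,\qquad\partial_sh^*=|\zeta|^2\ge\tfrac14 .
\end{equation}

We claim that
\begin{equation}\label{Fle0}
\cF(x,y)\le0\qquad\text{for }|y|\le1,\quad0<|x-y|\le r_0 .
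\end{equation}
This implies the proposition. Indeed, for $y=0$ we have $Y=0$, and the minimum is attained at $\omega=0$. So \eqref{Fle0} gives $u(x)\le(1-\alpha+\alpha\tau)|x|+\alpha\,e\cdot x$ for small $x$. Hence $|Du(0)-\alpha e|\le1-\alpha(1-\tau)$, and squaring yields \eqref{tilt}.

Suppose that \eqref{Fle0} fails. Since $|\cF|\le Cr$, the function $\cF$ attains a positive maximum on that set, at some point $(x,y)$.

\medskip
\noindent\textbf{Step 2:} \textsl{the maximum is interior.}
Since $u$ is $1$-Lipschitz and $Gr\le\alpha\tau/2$,
\begin{equation}\label{h0}
0<\frac{\cF}r\le1+h^*\le1+h(0)=\alpha(1-\tau-e\cdot\nu)+Gr\le2\alpha .
\end{equation}
In particular, $e\cdot\nu<1-\tau/2$. If $r=r_0$, flatness gives $u(x)-u(y)\le r\,e\cdot\nu+2\lambda\le(1-\tau/4)r$. Then $\cF/r\le2\alpha-\tau/4\le0$, which is impossible.

Suppose that $|y|=1$. The differential of $h$ at $0$, in the direction $\vartheta=(\beta,\mathsf A)$, is
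\[
\beta\big(\nu\cdot y-u(y)\big)+\nu\cdot\mathsf Ay+O(\alpha|\vartheta|).
\]
If the component of $y$ orthogonal to $\nu$ has length at least $\tau/16$, a suitable $\mathsf A$ of unit norm makes the second term at least $c\tau$. Otherwise, $y$ is within $\tau/8$ of $\nu$ or of $-\nu$, and
\[
|\nu\cdot y-u(y)|\ge|(\nu-e)\cdot y|-\lambda\ge(1-e\cdot\nu)-\frac\tau4-\lambda\ge\frac\tau8 .
\]
In both cases $|D_\vartheta h(0)|\ge c\tau$, because $\alpha/\tau$ is small. As $|D^2_\vartheta h|\le C$, it follows that $h^*\le h(0)-c\tau^2$. This contradicts \eqref{h0} if $\alpha/\tau^2$ is small enough. Thus $(x,y)$ is an interior maximum.

\medskip
\noindent\textbf{Step 3:} \textsl{moving both points.}
Let $\omega_*$ be the minimizer at $(x,y)$. Write $(\exp\omega_*)Z=\ell(Z^0,\mathsf RZ')$, with $\ell>0$ and $\mathsf R$ a rotation. Define $\tilde u(\ell\mathsf Rz)=\ell u(z)$ and $\tilde y=\ell\mathsf Ry$. Then $\cQ\tilde u=0$, and
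\[
\cH(x,y,\omega_*)=u(x)-\tilde u(\tilde y)+\cN(x-\tilde y,\omega_*).
\]
The smooth function $\cH(\cdot,\cdot,\omega_*)$ touches $\cF$ from above at the critical point $(x,y)$. Its gradient therefore vanishes there, that is,
\begin{equation}\label{samep}
Du(x)=D\tilde u(\tilde y)=-D_z\cN(x-\tilde y,\omega_*)\doteq p .
\end{equation}

Given $\xi\in\R^m$, set $x_t=x+t\xi$, $y_t=y+t\ell^{-1}\mathsf R^{-1}\xi$ and $H(t,\omega)=\cH(x_t,y_t,\omega)$. For $\omega=\omega_*$, the vector $Z'=x-\tilde y$ does not depend on $t$. Hence
\[
H_{tt}(0,\omega_*)=\big(D^2u(x)-D^2\tilde u(\tilde y)\big)(\xi,\xi).
\]
For $\vartheta\in\mathfrak g$, the derivative of $\exp$ at $\omega_*$ in the direction $\vartheta$ has the form $\omega_1\exp\omega_*$, with $\omega_1=(\beta,\mathsf A)\in\mathfrak g$ and $|\omega_1|\le C|\vartheta|$. By \eqref{samep},
\[
H_\omega(t,\omega_*)[\vartheta]=-(1,-p)\cdot\omega_1\big(\tilde u(\tilde y+t\xi),\tilde y+t\xi\big)+\text{a term independent of }t,
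\]
where the product is Euclidean. Differentiate at $t=0$. The dilation part drops out, because $(1,-p)\cdot(p\cdot\xi,\xi)=0$. We are left with
\[
H_{t\omega}(0,\omega_*)[\vartheta]=p\cdot\mathsf A\xi .
\]
Let $\Pi$ be the orthogonal projection onto $p^\perp$. Since $\mathsf A$ is skew-symmetric, $|H_{t\omega}|\le C|\Pi\xi|$. Moreover, $H_{\omega\omega}=r^{-1}D^2_\vartheta h\ge r^{-1}I$. Therefore
\[
0\ge\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}\cF(x_t,y_t)=H_{tt}-H_{t\omega}H_{\omega\omega}^{-1}H_{\omega t}\ge H_{tt}-Cr|\Pi\xi|^2 .
\]
In other words, $\mathsf N\doteq D^2u(x)-D^2\tilde u(\tilde y)-Cr\Pi\le0$.

By \eqref{samep}, the equations for $u$ at $x$ and for $\tilde u$ at $\tilde y$ have the same matrix $\mathsf a(p)$. This matrix is the identity on $p^\perp$, so $\tr(\mathsf a(p)\mathsf N)=-Cr\tr\Pi\ge-Cmr$. Since $\mathsf a(p)\ge I$ and $\mathsf N\le0$, we also have $\mathsf N(\nu,\nu)\ge\tr\mathsf N\ge\tr(\mathsf a(p)\mathsf N)$. We conclude that
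\begin{equation}\label{sync}
D^2u(x)(\nu,\nu)-D^2\tilde u(\tilde y)(\nu,\nu)\ge-C .
\end{equation}

\medskip
\noindent\textbf{Step 4:} \textsl{moving one point.}
Keep $x$ fixed, and move $y$ along a line with velocity $\xi=\mathsf R^{-1}\nu$. Note that $|\xi-\nu|\le C|\omega_*|\le Cr$. At the initial time, the derivatives of $r$, $\nu$ and $Y$ therefore satisfy
\[
\tfrac12\le\dot r^2\le1,\quad|\ddot r|\le Cr,\quad|\dot\nu|\le C,\quad|\ddot\nu|\le\frac Cr,\quad|\dot Y|\le2,\quad\ddot Y=\big(D^2u(y)(\xi,\xi),0\big).
\]
We differentiate \eqref{hstar} twice, and use $\partial_sh^*\ge\frac14$ and $Gr\le\alpha$. With $\partial_0h^*$ denoting the derivative in $Y^0$, we find
\begin{align*}
0\ge\ddot{\cF}&\ge-(1-r\partial_0h^*)\,D^2u(y)(\xi,\xi)+2G\dot r^2\partial_sh^*-C(1+G^2r)\\
&\ge-(1-r\partial_0h^*)\,D^2u(y)(\xi,\xi)+\frac G8,
\end{align*}
provided that $\alpha$ is small and $G$ is large. Since $r|\partial_0h^*|<1$, we obtain
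\[
D^2\tilde u(\tilde y)(\nu,\nu)=\ell^{-1}D^2u(y)(\xi,\xi)\ge0 .
\]
Next, keep $y$ fixed and move $x$ with velocity $\nu$. Now $\nu$ and $Y$ are constant, and the same computation gives $D^2u(x)(\nu,\nu)\le-G/8$. For large $G$, these two inequalities contradict \eqref{sync}. This proves \eqref{Fle0}.
\end{proof}

\subsection{Non-concentration of the flux}

The last estimate comes from testing the equation with the difference between $u$ and a McShane envelope of slope $1-\delta$.

\begin{proposition}\label{P:conc}
Let $u$ weakly solve $-\cQ u=\rho$ near $\overline B_{3R}$, where $\rho$ is a finite measure. Let $\delta\in(0,1)$ and $r\in(0,R]$, and suppose that
\begin{equation}\label{chord}
|u(x)-u(y)|\le(1-\delta)|x-y|\qquad\text{whenever }x,y\in\overline B_{3R},\ \ |x-y|\ge r .
\end{equation}
Set $w=g'(|Du|)$ and $S=g'(1-\delta/2)$. Then there is an open set $U\subset B_{2R}$, containing almost every point of $B_R\cap\{w>S\}$, such that
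\begin{align}
|U|&\le2\,\big|B_{2R}\cap\{|Du|\ge1-2m\delta\}\big|,\label{U1}\\
\int_Uw\di x&\le2m\int_U\min\{w,S\}\di x+2r\,|\rho|(B_{2R}).\label{U2}
\end{align}
\end{proposition}

\begin{proof}
On $B_{3R}$, define
\[
v(x)=\min_{P\in\overline B_R}\big\{u(P)+(1-\delta)|x-P|\big\},\qquad\eta=(u-v)_+,\qquad U=\{\eta>0\}.
\]
Let $x\in U$, and let $P$ realize the minimum. By \eqref{chord} and $|Du|\le1$,
\begin{equation}\label{eta}
0<|x-P|<r,\qquad\eta(x)\le\delta|x-P| .
\end{equation}
So $U\subset B_{2R}$ and $\eta\in\Lip_c(B_{3R})$, and $|Dv|=1-\delta$ a.e. in $U$. If $x\in B_R\setminus U$, then $u(x)-u(P)\le(1-\delta)|x-P|$ for all $P\in B_R$. Hence $|Du|\le1-\delta$ a.e. in $B_R\setminus U$, which gives the stated inclusion. We may assume that $U\ne\emptyset$.

We first show that
\begin{equation}\label{mean}
\int_U(1-|Du|)\di x\le m\delta|U| .
\end{equation}
By \eqref{eta}, near each point of $U$ the function $v$ is a minimum of cones whose vertices stay away from that point. It is therefore locally semiconcave in $U$, and the singular part of its distributional Laplacian is nonpositive. At almost every point, its Hessian is at most that of the touching cone. Using \eqref{eta} again, we obtain
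\[
\Delta v\le(1-\delta)(m-1)\frac\delta\eta\qquad\text{in the sense of distributions on }U .
\]
Test this inequality with $(\eta-s)_+$ and let $s\to0$:
\[
-(1-\delta)(m-1)\delta|U|\le\int_UDv\cdot(Du-Dv)\di x\le(1-\delta)\int_U\big(|Du|-1+\delta\big)\di x .
\]
This proves \eqref{mean}, and Markov's inequality gives \eqref{U1}.

Now test the equation with $\eta$. Since $\eta\le\delta r$,
\begin{equation}\label{testeta}
\int_Uw\big(|Du|-1+\delta\big)\di x\le\int_U\sigma(Du)\cdot(Du-Dv)\di x\le\delta r\,|\rho|(B_{2R}).
\end{equation}
Where $w>S$ we have $1-|Du|<\delta/2$, so
\[
w(1-|Du|)\le\frac\delta2w+\min\{w,S\}(1-|Du|).
\]
In the last product, the first factor is a nondecreasing function of $|Du|$ and the second is decreasing. By Chebyshev's integral inequality, the mean of the product over $U$ is at most the product of the means. Together with \eqref{mean}, this gives
\[
\int_Uw(1-|Du|)\di x\le\frac\delta2\int_Uw\di x+m\delta\int_U\min\{w,S\}\di x .
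\]
Inserting this into \eqref{testeta} proves \eqref{U2}.
\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

\subsection{Proof of Theorem \ref{T:reg}}

Part (ii) is local. The statement on light segments follows from Lemmas \ref{L:visc} and \ref{L:peel}. The regularity follows from Corollary \ref{C:grad}, applied to a constant sequence, and from (F2).

For (i), the action may be identically infinite on $\cY_\phi(\Omega)$, so we approximate the boundary datum. Let $\bar\phi\in\cY_\phi(\Omega)$ and $\phi_j=(1-1/j)\phi$. The convex functional $I_\rho$ is finite at $(1-1/j)\bar\phi$, and it is lower semicontinuous under uniform convergence of weakly spacelike functions. By (F1), it has a minimizer $u_j$ in $\cY_{\phi_j}(\Omega)$. By Lemma \ref{L:visc}, $u_j\in\cV_\Lambda(\Omega)$ with $\Lambda=\|\rho\|_\infty$.

A subsequence converges uniformly to some $u\in\cY_\phi(\Omega)\cap\cV_\Lambda(\Omega)$, which is spacelike by Lemma \ref{L:peel}(a). Let $\Omega'\Subset\Omega$. Corollary \ref{C:grad} gives $|Du_j|\le1-\theta$ in $\Omega'$ for large $j$. Small variations supported in $\Omega'$ are then admissible, so $-\cQ u_j=\rho$ there. By (F2), $u_j\to u$ in $C^1_\loc(\Omega')$. Hence $u$ is a weak solution with the stated regularity. Uniqueness follows from Lemma \ref{L:comp}. \qed

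\subsection{Proof of Theorem \ref{T:bern}}

An affine function of slope $1$ has infinite flux, so it is not a weak solution. By Lemmas \ref{L:visc} and \ref{L:peel}(b), $u$ is therefore spacelike. By Theorem \ref{T:reg}(ii), it is smooth and strictly spacelike. Each directional derivative $z$ of $u$ solves
\begin{equation}\label{lin}
\diver\big(\mu(|Du|)\,\mathsf a(Du)Dz\big)=0 .
\end{equation}
Assume that $u(0)=0$, and set $u_j(x)=u(jx)/j$. Along a subsequence, $u_j\to u_\infty\in\cV_0(\R^m)$ locally uniformly.

Suppose first that $u_\infty$ is spacelike. Corollary \ref{C:grad} gives $|Du_j|\le1-\theta$ on $B_1$ for large $j$, and so $|Du|\le1-\theta$ on $\R^m$. Equation \eqref{lin} is then uniformly elliptic, and its bounded entire solutions are constant by the De Giorgi--Nash--Moser theorem. Hence $u$ is affine.

Otherwise, Lemma \ref{L:peel}(b) gives $u_\infty(x)=e\cdot x$ with $|e|=1$. We show that this cannot happen. Fix $\tau\in(0,\frac12)$. For large $j$, Proposition \ref{P:tilt} applies to $u_j$ around every point of $B_1$. Setting $z_j=(1-2\tau-\partial_eu_j)_+$, we obtain
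\[
|Du_j|^2\le1-2\alpha\tau\qquad\text{on }B_1\cap\{z_j>0\}.
\]
The function $z_j$ is a weak subsolution of \eqref{lin}, written for $u_j$. It remains one if we replace the coefficient matrix by $I$ on $\{z_j=0\}$, where $Dz_j=0$ a.e. The new matrix is bounded and uniformly elliptic on $B_1$, with constants independent of $j$. The local maximum principle \cite[Theorem 8.17]{GT} gives
\[
z_j(0)^2\le C\int_{B_1}z_j^2\di x\le2C\int_{B_1}(1-\partial_eu_j)\di x,\qquad C=C(g,m,\tau).
\]
The right-hand side tends to $0$, because $Du_j\rightharpoonup e$ weakly. But $Du_j(0)=Du(0)$, so $\partial_eu(0)\ge1-2\tau$. Letting $\tau\to0$ contradicts $|Du(0)|<1$. \qed

\subsection{Proof of Theorems \ref{T:meas} and \ref{T:measRm}}

In Theorem \ref{T:meas}, (ii) clearly implies (iii). The implication (iii) $\Rightarrow$ (i) and Theorem \ref{T:measRm}(ii) follow from Theorem \ref{T:dip} below, since the dilation $u\mapsto\ell u(\cdot/\ell)$ multiplies point charges by $\ell^{m-1}$. It remains to prove existence, so we assume that $\cJ_m(g)=\infty$.

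\medskip
\noindent\textbf{Step 1:} \textsl{approximation.}
For $j\ge2$, let $\beta_j$ be smooth and nondecreasing on $[0,1)$, equal to $1$ on $[0,1-1/j]$ and to $(1-t)^{-1}$ near $1$. Let $g_j$ be the Lagrangian with permittivity $\mu\beta_j$. It is admissible, and $g_j'\ge g'$. Its ellipticity ratio is at least $(1-t)^{-1}$ near $1$, so it satisfies \eqref{G2}.

By mollification, choose bounded functions $\rho_j$ that converge to $\rho$ against compactly supported continuous functions, with $\|\rho_j\|_{L^1}\le|\rho|(\Omega)$. Let $u_j$ be the solution given by Theorem \ref{T:reg} for $g_j$ and $\rho_j$. If $\Omega$ is bounded, we take the boundary datum $\phi$. If $\Omega=\R^m$, we solve in $B_j$ with zero datum and extend by zero. We write $\sigma_j$ for the flux map of $g_j$, and $w_j=g_j'(|Du_j|)$.

\medskip
\noindent\textbf{Step 2:} \textsl{along a subsequence, $u_j\to u$ locally uniformly, $u$ satisfies the boundary condition, and $w_j$ is bounded in $L^1_\loc$.}

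Let $\Omega$ be bounded, and let $h_j\in\cY_\phi(\Omega)$ be the solution for $g_j$ with zero charge. By (F1), we may assume that $u_j\to u$ and $h_j\to h$ in $C(\overline\Omega)$. The limit $h$ lies in $\cV_0(\Omega)\cap\cY_\phi(\Omega)$, so it is spacelike. Given a compact set $K\subset\Omega$, Corollary \ref{C:grad} yields $\theta>0$ such that $|Dh_j|\le1-2\theta$ on $K$ for large $j$. Test the difference of the two equations with $T_s(u_j-h_j)$, and let $s\to0$:
\[
\int_\Omega\big(\sigma_j(Du_j)-\sigma_j(Dh_j)\big)\cdot(Du_j-Dh_j)\di x\le|\rho|(\Omega)\,\|u_j-h_j\|_\infty\le C .
\]
The integrand is nonnegative. On $K$, for large $j$, it is at least
\[
w_j(|Du_j|-1+2\theta)-2g'(1-2\theta)\ge\theta w_j-3g'(1-\theta).
\]
Thus $\int_Kw_j$ is bounded.

Let $\Omega=\R^m$. Testing with $T_s(u_j)$ gives
\begin{equation}\label{energy}
\int|Du_j|^2\di x\le\int w_j|Du_j|\di x\le|\rho|(\R^m)\,\|u_j\|_\infty .
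\end{equation}
Since $u_j$ is $1$-Lipschitz, $|u_j|\ge\|u_j\|_\infty/2$ on a ball of radius $\|u_j\|_\infty/2$. Sobolev's inequality then gives $\|u_j\|_\infty^m\le C\int|Du_j|^2$. Hence all terms in \eqref{energy} are bounded, and $w_j$ is bounded in $L^1_\loc$. A subsequence of $u_j$ converges locally uniformly to a $1$-Lipschitz function $u\in L^{2m/(m-2)}(\R^m)$. Such a function vanishes at infinity.

\medskip
\noindent\textbf{Step 3:} \textsl{the gradients converge, and $u$ is spacelike.}
Let $0\le\zeta\in C_c^\infty(\Omega)$. Testing the equation with $\zeta(u_j-u)$ and using Step 2, we get
\[
\int\zeta\,\sigma_j(Du_j)\cdot(Du_j-Du)\di x\to0 .
\]
Fix $s\in(0,1)$ and put $q=(1-s)Du$. For large $j$ we have $\sigma_j(q)=\sigma(q)$, and \eqref{mon} gives
\[
\int\zeta|Du_j-q|^2\di x\le o(1)+s\int\zeta w_j\di x-\int\zeta\,\sigma(q)\cdot(Du_j-q)\di x .
\]
The field $\sigma(q)$ is bounded, so the last integral tends to $s\int\zeta\,\sigma(q)\cdot Du\ge0$. Letting $j\to\infty$ and then $s\to0$, we find that $Du_j\to Du$ in $L^2_\loc$.

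Along a further subsequence, $Du_j\to Du$ a.e., and therefore $w_j\to w\doteq g'(|Du|)\in[0,\infty]$ a.e. By Fatou's lemma, $w\in L^1_\loc$. In particular $|Du|<1$ a.e., and $\sigma_j(Du_j)\to\sigma(Du)$ a.e. By Lemma \ref{L:seg}, $u$ is spacelike.

\medskip
\noindent\textbf{Step 4:} \textsl{the fluxes converge in $L^1_\loc$.}
Fix a ball $\overline B_{3R}\subset\Omega$ and $r\in(0,R]$. Since $u$ is spacelike, for all small $\delta$ it satisfies \eqref{chord} with $2\delta$ in place of $\delta$. Fix such a $\delta$. For large $j$, the function $u_j$ satisfies \eqref{chord}, and $g_j'(1-\delta/2)=g'(1-\delta/2)=S$. Let $U_j$ be the set given by Proposition \ref{P:conc} for $u_j$ and $g_j$. By \eqref{U1} and a.e. convergence, for large $j$,
\[
|U_j|\le\varpi(\delta)\doteq2\,\big|B_{2R}\cap\{|Du|\ge1-2m\delta\}\big|+\delta .
\]
Also, $\min\{w_j,S\}\to\min\{w,S\}$ in $L^1(B_{2R})$. Hence \eqref{U2} gives
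\[
\limsup_{j\to\infty}\int_{B_R\cap\{w_j>S\}}w_j\di x\le2m\sup_{E\subset B_{2R},\ |E|\le\varpi(\delta)}\int_Ew\di x+2r\,|\rho|(\Omega).
\]
As $|Du|<1$ a.e., $\varpi(\delta)\to0$ when $\delta\to0$. We can make the right-hand side arbitrarily small by choosing first $r$ and then $\delta$. So the sequence $w_j$ is uniformly integrable on $B_R$. By Vitali's theorem, $\sigma_j(Du_j)\to\sigma(Du)$ in $L^1(B_R)$.

Passing to the limit in the equations shows that $u$ is a weak solution to \eqref{E}. It is unique by Lemma \ref{L:comp}. Since it is spacelike, Theorem \ref{T:reg}(ii) shows that it is smooth and strictly spacelike outside $\supp\rho$. If $\Omega=\R^m$, its energy is finite by \eqref{energy} and Fatou's lemma. \qed

\section{Dipoles without a field}\label{S:dip}

We write $x=(x_1,y)\in\R\times\R^{m-1}$, and we set $e=(1,0)$ and $R=100$.

\begin{theorem}\label{T:dip}
Let $\cJ_m(g)<\infty$. Let $\Omega=B_{5R}$ and $\phi=0$, or let $\Omega=\R^m$ and $m\ge3$. There is $A_0=A_0(g,m)$ such that, if \eqref{E} has a weak solution for $\rho=a(\delta_e-\delta_{-e})$ with $a>0$, then $a\le A_0$.
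\end{theorem}

\begin{proof}
Let $u$ be a weak solution, and let $\Omega^+=\Omega\cap\{x_1>0\}$. The constants $\theta,b,c$ below do not depend on $a$.

\medskip
\noindent\textbf{Step 1:} \textsl{first bounds.}
By uniqueness, $u$ is odd in $x_1$. Lemma \ref{L:comp}, applied in $\Omega^+$ and in $\Omega^+\setminus\{e\}$, gives $0\le u\le u(e)$ in $\Omega^+$. Since $u\not\equiv0$ and $|Du|\le1$, we have
\[
0<u(e)\le1,\qquad u\le x_1\quad\text{in }\Omega^+ .
\]
In particular, $|u|\le1$ and chords of length $3$ have slope at most $2/3$. Proposition \ref{P:grad}, applied in balls of radius $72$, gives $\theta=\theta(m)>0$ such that
\begin{equation}\label{far}
|Du|\le1-\theta\qquad\text{near }\{R\le|x|\le4R\}.
\end{equation}

By Lemma \ref{L:peel}, a light segment in $\Omega\setminus\{\pm e\}$ extends until both ends lie in $\partial\Omega\cup\{\pm e\}$. Its length is at most $2$, and its ends cannot both lie on $\partial\Omega$, where $u=0$. The only possibility is the segment $\Gamma$ from $-e$ to $e$. So $u$ is spacelike in $\Omega\setminus\Gamma$.

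Let $\Psi(s)=\int_0^s(g')^{-1}(bt^{1-m})\di t$, which is concave. Since $\Psi'(s)\le\min\{1,bs^{1-m}\}$, we can fix $b>0$ so that $\Psi\le1$ on $[0,\diam\Omega)$. The function $1-\Psi(|x-e|)$ is nonnegative in $\Omega$, solves the equation with zero charge away from $e$, and equals $1$ at $e$. By comparison, it lies above $u$ in $\Omega^+$. By concavity,
\begin{equation}\label{top}
u(1,y)\le1-\frac{\Psi(R)}{R^2}|y|^2\qquad\text{for }|y|\le R .
\end{equation}

\medskip
\noindent\textbf{Step 2:} \textsl{a barrier.}
On $Z=\{0<x_1<1,\ 0<|y|<R\}$, let
\[
v=x_1-c\,(x_1+x_1^2)|y|^2 .
\]
Then $\Delta v\le0$. As $c\to0$, uniformly on $Z$,
\begin{align*}
|Dv|^2&=1-2c(1+2x_1)|y|^2+O(c^2|y|^2),\\
D^2v(Dv,Dv)&=-2c|y|^2+O(c^2|y|^2).
\end{align*}
For small $c>0$, the function $v$ is thus strictly spacelike in $Z$, and $\cQ v\le0$ by \eqref{a}. We also require $2cR^2\le\min\{\theta,\Psi(R)\}$. Then $u\le v$ on $\partial Z$. Indeed, this follows from $u\le x_1$ where $x_1=0$ or $y=0$, from \eqref{far} where $|y|=R$, and from \eqref{top} where $x_1=1$. By Lemma \ref{L:comp},
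\begin{equation}\label{barrier}
u(x_1,y)\le(1-c|y|^2)\,x_1\qquad\text{in }Z .
\end{equation}

\medskip
\noindent\textbf{Step 3:} \textsl{the flux through the plane of symmetry.}
The flux of $u$ may be singular on $\Gamma$, so we first approximate $u$. For $t\in(\frac12,1)$, let $u_t$ solve $\cQ u_t=0$ in $B_{4R}\setminus\{\pm e\}$, with boundary values $tu$ on $\partial B_{4R}\cup\{\pm e\}$. The function $tu$ is spacelike, so Theorem \ref{T:reg} applies. The solution $u_t$ is smooth and strictly spacelike away from $\pm e$, and it is odd in $x_1$. By comparison,
\[
\max\{0,\,u-(1-t)\}\le u_t\le u\qquad\text{in }B_{4R}\cap\Omega^+ .
\]
So $u_t\to u$ uniformly as $t\to1$. By Corollary \ref{C:grad} and (F2), the convergence holds in $C^1_\loc(B_{4R}\setminus\Gamma)$. On the plane $x_1=0$ we have $|Du_t|=\partial_1u_t$. Hence \eqref{barrier} and \eqref{far} give
\begin{equation}\label{plane}
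|Du_t(0,y)|\le\begin{cases}1-c|y|^2&\text{if }|y|<R,\\1-\theta&\text{if }R\le|y|\le3R.\end{cases}
\end{equation}

Let $k=u(e)/2$. Fix $\zeta\in C_c^\infty(B_{3R})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{2R}$. Test the equation for $u$ with the Lipschitz function equal to $\zeta\min\{u/k,1\}$ in $\Omega^+$ and to $0$ elsewhere:
\begin{equation}\label{aeq}
a\le\frac1k\int_{\Omega^+\cap\{u<k\}}\zeta\,\sigma(Du)\cdot Du\di x+\int g'(|Du|)|D\zeta|\di x .
\end{equation}
The function $\zeta(1-u_t/k)_+$ vanishes near $e$. We apply the divergence theorem in $\Omega^+$ to its product with $\sigma(Du_t)$, and obtain
\begin{multline*}
\frac1k\int_{\Omega^+\cap\{u_t<k\}}\zeta\,\sigma(Du_t)\cdot Du_t\di x\\
\le\int_{\{|y|\le3R\}}g'(|Du_t(0,y)|)\di y+\int g'(|Du_t|)|D\zeta|\di x .
\end{multline*}
Since $u_t\le u$, the domain on the left contains the one in \eqref{aeq}, within the support of $\zeta$. Let $t\to1$. By Fatou's lemma, \eqref{plane} and \eqref{far},
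\[
a\le\int_{\{|y|<R\}}g'(1-c|y|^2)\di y+C(m)\,g'(1-\theta)\doteq A_0 .
\]
The constant $A_0$ does not depend on $a$. It is finite because $\cJ_m(g)<\infty$; see \eqref{Jy}.
\end{proof}

\appendix

\section{Admissible models}

In a nonlinear electrodynamics with no magnetic field, the electric field is $\mathbf E=-Du$ and the displacement is $\mathbf D=\mu(|\mathbf E|)\mathbf E$. Equation \eqref{E} is Gauss's law $\diver\mathbf D=\rho$. The energy density is $tg'(t)-g(t)$, evaluated at $t=|\mathbf E|$. It lies between $\frac12tg'(t)$ and $tg'(t)$, which explains the notion of finite energy in Theorem \ref{T:measRm}.

The inequality $\mu'\ge0$, that is, $\mathcal L''\ge0$, is one of the conditions that prevent small disturbances of an electric background from travelling faster than light \cite{SPL}. Conversely, Russo and Townsend \cite{RT} showed that a function with $\mathcal L'\ge1$ and $\mathcal L''\ge0$ is the Lagrangian, at zero magnetic field, of a causal and duality invariant theory. These facts motivate \eqref{G1}, but they are not used in the proofs.

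Finally, we verify \eqref{G2} for convex constitutive laws. This covers every $g$ given by a power series with nonnegative coefficients, and in particular the family $\mu=(1-t^2)^{-\gamma}$.

\begin{lemma}\label{L:convex}
If $g$ is admissible and $g'$ is convex near $1$, then \eqref{G2} holds.
\end{lemma}

\begin{proof}
Suppose that $\kappa(t)\le(1-t)^{-1}$ for all $t$ near $1$. Then the integrand in \eqref{G2} equals $\kappa=t(\log g')'$ there, and its integral diverges.

Otherwise, there are $t_n\to1$ with $\kappa(t_n)>(1-t_n)^{-1}$. The function $\psi=g'/g''=t/\kappa$ satisfies $\psi(t_n)\le1-t_n$, and $\psi'=1-g'g'''/(g'')^2\le1$ near $1$. For large $n$, it follows that $\psi\le2(1-t_n)$ on $(t_n,1)$. The integral in \eqref{G2} over $(t_n,1)$ is then at least $t_n/2$. These tails do not tend to zero, so the integral diverges.
\end{proof}

\end{document}
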